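\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\ap}{\mathrm{ap}}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
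\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\title[Anomalous dissipation with nonnegative vorticity]{Anomalous dissipation for the 2D Euler equations\\ with nonnegative vorticity in $L^p$, $p<3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the exponent $3/2$ in the $L^p$ vorticity criterion for energy conservation in planar ideal fluids is sharp, even for vorticities of one sign. For every $p<3/2$ we construct weak solutions of the 2D Euler equations with nonnegative, compactly supported vorticity in $L^p$ whose energy is, up to an additive constant, any prescribed Lipschitz function of time. In particular, energy conservation fails in Delort's class. The vorticity is a countable sum of patches transported by the flow, so all Casimirs are conserved, and the energy is lost or gained at a single point. The proof does not use convex integration. It desingularizes an infinite nested family of point vortex polygons, locked in a chain of three-body resonances that carries energy across all scales.
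\end{abstract}

\maketitle

\section{Introduction}

An ideal incompressible fluid filling the plane obeys the Euler equations, which in terms of the vorticity $\om$ and the velocity $u$ read
\begin{equation}\label{euler}
\pd_t\om+\Div(u\om)=0,\qquad u=K*\om,\qquad K(x):=\frac{x^\perp}{2\pi|x|^2}.
\end{equation}
Smooth, compactly supported solutions conserve the energy
\[
E[\om]:=-\frac1{4\pi}\iint\log|x-x'|\,\om(x)\,\om(x')\dd x\dd x' .
\]
This equals $\frac12\|u\|_{L^2}^2$ when the total circulation vanishes. In general, its increments are those of the kinetic energy.

Much of the theory of \eqref{euler} deals with vorticity that concentrates on small sets. Concentration at points leads to the point vortex system, which was justified by Marchioro and Pulvirenti~\cite{MP}; finer descriptions of the vortex cores were obtained in \cite{Gallay,DDMW}. Concentration on a curve leads to vortex sheets. Enciso, Fern\'andez and Meyer~\cite{EFM} proved that every closed analytic sheet is, for a short time, a limit of smooth Euler flows. Without analyticity one has Delort's theorem~\cite{Delort}, which produces weak solutions whose vorticity is a nonnegative measure in $H^{-1}_{\rm loc}$. As recalled in~\cite{EFM}, the structure of the solutions in this class is not understood. A basic question is whether the sign condition, which yields existence, also forces the conservation of energy. There is evidence in favor: regular sheets conserve energy~\cite{Shv}, and for data of one sign the viscous dissipation vanishes in the inviscid limit~\cite{DP}.

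A second question is how much integrability of the vorticity is needed for energy conservation. On the scale of H\"older spaces for the velocity, the threshold is Onsager's exponent $1/3$ \cite{CET,Isett,GR}. For $\om\in L^p$, the same scaling predicts the threshold $p=3/2$. This problem is different from that of uniqueness, which has recently been shown to fail even for large $p$ \cite{Choi,Coi,HQSZ}. Two earlier works are closest to ours.

The first is due to Cheskidov, Lopes Filho, Nussenzveig Lopes and Shvydkoy~\cite{CLNS}, who work on the torus. Sharpening a result of Duchon and Robert~\cite{DR}, they proved that the energy is conserved if $\om\in L^\infty_tL^{3/2}_x$. They also found a vector field with nonzero energy flux and vorticity in $L^p$ for all $p<3/2$, but this field does not solve the Euler equations.

The second is due to Bru\`e, Colombo and Kumar~\cite{BCK}. By convex integration they built nonconservative solutions on the torus with $\om\in L^\infty_tL^p_x$, for $p$ up to about $1+\frac1{6500}$. Their vorticities change sign and are not renormalized solutions of the transport equation. They conjectured that nonconservative solutions exist for every $p<3/2$ \cite[Conjecture~1.4]{BCK}.

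The goal of this paper is to answer both questions in the plane. A short version of our result follows; Theorem~\ref{T.main} gives the precise one.

\begin{theorem}\label{T.intro}
Let $1\le p<3/2$, let $T>0$, and let $e:[0,T]\to\R$ be Lipschitz. Then \eqref{euler} has a nonnegative, compactly supported weak solution $\om\in C([0,T],L^p(\R^2))$ such that
\[
E[\om(t)]-E[\om(0)]=e(t)-e(0)\qquad\text{for all }t\in[0,T].
\]
The vorticity is locally bounded away from the origin and is transported by the flow of $u$.
\end{theorem}

For decreasing $e$, these solutions satisfy the local energy inequality. Their velocities lie locally in $B^{s}_{3,\infty}$ with $s=\frac53-\frac2p$, which tends to Onsager's exponent as $p\to3/2$. If one gives up the sign, the velocity can be taken in $L^2(\R^2)$; see Remark~\ref{R.L2}.

The mechanism is that of a train of gears. Consider concentric regular polygons of point vortices, where the $n$-th polygon has circulation of order $\mu^n$ and angular velocity $\Om_n\approx a^n$, with $\mu<1$ and $a$ an integer. Any three consecutive polygons satisfy the resonance relation
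\[
\Om_{n+1}-(a+1)\Om_n+a\Om_{n-1}\approx0 .
\]
If all these resonances are locked, the $n$-th polygon can transmit a power of order $(a\mu^2)^n$. When $a\mu^2>1$, a fixed power can therefore travel down the whole chain. The torque it requires decays like $a^{-n}$, so no force remains at the origin. To obtain an Euler flow we replace the point vortices by patches of vorticity $\nu_n$. These patches must survive about $a^n$ turns of their polygon, and we show that they do even if $\nu_n$ grows only slightly faster than $a^n$. Then $\|\om\|_{L^p}^p$ behaves like $\sum\mu^na^{n(p-1)}$, and the convergence of this series is compatible with $a\mu^2>1$ exactly when $p<3/2$.

Several ingredients are classical. The transmission of torque through a three-body resonance is familiar from the Laplace resonance of Jupiter's moons~\cite{Yoder}, and states of constant energy flux are known in dyadic models~\cite{CFP}. We use resonant averaging~\cite{AKN}, Wa\.zewski's topological principle~\cite{Waz}, and the expansions to all orders of slow manifold and adiabatic theory~\cite{MacKay,Nenciu}. The versions we need, which are uniform in the number of scales, are proved below.

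The construction uses a rotational symmetry of high order, so it does not apply directly to the torus. Also, our solutions are limits of systems that are driven at smaller and smaller scales. We do not decide whether energy is conserved by those solutions in Delort's class that are limits of unforced smooth flows.

Section~\ref{S.setup} introduces the configurations and states the main result. Section~\ref{S.proof} deduces it from three propositions, whose proofs occupy the rest of the paper. Section~\ref{S.res} treats the resonant chain of point vortices, Section~\ref{S.kernel} the Biot--Savart law on the patches, and Section~\ref{S.core} the long-time stability of the patches.

\section{Geometric setup and main result}\label{S.setup}

We identify $\R^2$ with $\C$ and write $v\times w:=\Im(\bar vw)$. It suffices to consider $p\in(\frac43,\frac32)$. Set
\[
a:=100,\qquad \mu:=a^{-\frac12+\delta},\qquad\beta:=\mu^2,\qquad b:=a^{1+8\delta},
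\]
where $\delta\in(0,\frac1{20})$ is fixed so that $a^\delta$ is transcendental and
\begin{equation}\label{Lp}
\mu\, b^{p-1}<1 .
\end{equation}
Then $\mu$ and $b$ are transcendental, and $1<a\beta<2$.

There are three more parameters, chosen in this order: a large integer $k$, a small $\ep>0$, and a large integer $N$ that will tend to infinity. Outside Section~\ref{S.res}, implicit constants may depend on $\delta$ and $k$. They never depend on $\ep$, on $N$, or on the indices of the levels.

Level $n\ge0$ consists of $k$ vortices, obtained from one another by rotations of angle $2\pi/k$. Its total circulation is $2\pi m_n$, and each of its vortices has vorticity $\nu_n$ and area $\pi\rho_n^2$, where
\[
m_n:=(1-\mu)\mu^n,\qquad \nu_n:=\ep^{-2}b^n,\qquad \rho_n^2:=\frac{2m_n}{k\nu_n}.
\]

Suppose first that the vortices are points, located at $e^{2\pi il/k}z_n$ for $0\le n\le N$, and that the remaining circulation $2\pi\mu^{N+1}$ sits at the origin. Level $j$ induces the conjugate velocity $-im_jx^{k-1}/(x^k-z_j^k)$ at the point $x$. Hence the point vortex equations are
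\begin{equation}\label{PV}
\dot z_n=i\Om_n\bar g_nz_n,\qquad
g_n:=1+\kappa\sum_{j>n}\mu^{j-n}f(X_{nj})-\kappa\sum_{j<n}\mu^{j-n}f(X_{jn}),
\end{equation}
with the notation
\[
f(X):=\frac X{1-X},\quad X_{nj}:=\Big(\frac{z_j}{z_n}\Big)^k,\quad
G_n:=\mu^{n+1}+\frac{k-1}{2k}m_n,\quad\Om_n:=\frac{G_n}{|z_n|^2},\quad\kappa:=\frac{m_n}{G_n}.
\]
The number $\kappa$ does not depend on $n$. The positions $z=(z_0,\dots,z_N)$ will stay in the open set
\[
\cZ:=\big\{\tfrac12<\Om_0<2,\ \ a^{1-\delta}<\Om_{n+1}/\Om_n<a^{1+\delta}\text{ for }0\le n<N\big\}.
\]
On $\cZ$ we have $|z_{n+1}|\le|z_n|/10$ and $\Om_n\ge\frac12\beta^{-n}$. The relative size $\ep_n:=\rho_n/|z_n|$ of the cores satisfies
\begin{equation}\label{epn}
\ep_n^2=\frac{2\kappa}k\,\frac{\Om_n}{\nu_n}\lesssim\ep^2a^{-7\delta n}.
\end{equation}

To describe patches, let $A^s$ be the Banach algebra of functions $\xi(\al)=\sum_{r\in\mathbb Z}\xi_re^{ir\al}$ with finite norm $\sum(1+|r|)^s|\xi_r|$. We write $\|\cdot\|$ for the norm of $A^1$, and set
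\[
[\Xi]:=\min_{\al_0\in\R}\|\Xi-e^{i(\al+\al_0)}\|.
\]
If $[\Xi]\le\frac1{10}$, then $\Xi$ is a $C^1$ Jordan curve. A \emph{configuration} is a family of curves
\[
\Ga_n=z_n+\rho_n\Xi_n,\qquad0\le n\le N,
\]
where $z\in\cZ$, $[\Xi_n]<\frac1{10}$, the point $z_n$ is the centroid of the region $D_n$ enclosed by $\Ga_n$, and $\Xi_n=e^{i\al}$ for $n>N/2$. Thus the inner half of the levels consists of discs. The configuration is \emph{normalized} if $|D_n|=\pi\rho_n^2$ for all $n$. Its vorticity is
\begin{equation}\label{omN}
\om^N:=\sum_{n=0}^N\sum_{l=0}^{k-1}\nu_n\mathbf 1_{e^{2\pi il/k}D_n}+\nu_N\mathbf 1_{D_*},
\end{equation}
where $D_*$ is the disc centered at $0$ with $\nu_N|D_*|=2\pi\mu^{N+1}$. For small $\ep$, all these sets have disjoint closures.

\begin{theorem}\label{T.main}
Let $p\in(\frac43,\frac32)$, let $k$ be large enough, and let $\ep$ be small enough depending on $k$. For every Lipschitz function $e:[0,1]\to\R$ with $\|\dot e\|_{L^\infty}\le\ep$, there are $C^1$ Jordan domains $D_n(t)$, for $n\ge0$ and $t\in[0,1]$, such that
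\[
\om(\cdot,t):=\sum_{n=0}^\infty\sum_{l=0}^{k-1}\nu_n\mathbf 1_{e^{2\pi il/k}D_n(t)},\qquad u:=K*\om,
\]
have the following properties.
\begin{itemize}
\item[\rm(i)] The patches are pairwise disjoint, and $D_n(t)\subset\{0<|x|\le2\cdot10^{-n}\}$. Moreover, $\om\in C([0,1],L^p)$ and $u\in C([0,1],L^3\cap L^4)$.
\item[\rm(ii)] Equation \eqref{euler} holds in the sense of distributions on $\R^2\times(0,1)$. So does $\pd_tu+\Div(u\otimes u)+\nabla\Pi=0$, with a pressure $\Pi\in C([0,1],L^{3/2})$.
\item[\rm(iii)] Each patch is transported by the flow of $u$. In particular, the distribution function of $\om(\cdot,t)$ does not depend on $t$.
\item[\rm(iv)] We have $E[\om(t)]-E[\om(0)]=e(t)-e(0)$ for all $t$, and
\[
\pd_t\frac{|u|^2}2+\Div\Big[\Big(\frac{|u|^2}2+\Pi\Big)u\Big]=\dot e(t)\,\delta_{x=0}.
\]
\end{itemize}
\end{theorem}

Theorem~\ref{T.intro} follows by scaling: the map $\om\mapsto T^{-1}\om(x/R,t/T)$ preserves \eqref{euler} and multiplies energy increments by $R^4/T^2$, and we may take $R$ large.

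\section{Proof of the main result}\label{S.proof}

We first introduce a system with finitely many levels, in which the power $\dot e$ is supplied to the innermost one. We then find initial data for which this system keeps its structure up to time $1$, uniformly in $N$. Finally we let $N\to\infty$. In Steps 1 and 2 we assume that $e\in C^1$, with $|\dot e|\le\ep$.

\subsection*{Step 1: The truncated system}
Given a configuration $\Ga$ with velocity $u=K*\om^N$, let
\[
F_n(\Ga):=u\circ\Ga_n\quad\text{if }n\le N/2,\qquad F_n(\Ga):=u(z_n)\quad\text{if }n>N/2.
\]
The truncated system is
\begin{equation}\label{trunc}
\pd_t\Ga_n=F_n(\Ga)\quad(n<N),\qquad\pd_t\Ga_N=F_N(\Ga)+\sigma z_N,\qquad
\sigma:=-\frac{\dot e(t)}{2\pi m_N\Im(\bar z_Nu(z_N))}.
\end{equation}
So the outer patches move with the fluid, the discs are translated rigidly, and the last level is also pushed radially.

\begin{proposition}\label{P.trunc}
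System \eqref{trunc} is an ordinary differential equation on the set of configurations, with a bounded and locally Lipschitz right-hand side. It preserves the areas $|D_n|$. Its normalized solutions satisfy $\frac{\mathrm d}{\mathrm dt}E[\om^N]=\dot e$, and their centroids obey
\begin{equation}\label{PVpert}
\dot z_n=(i\Om_n\bar g_n+\sigma_n)z_n,\qquad0\le n\le N,
\end{equation}
with continuous complex functions $\sigma_n(t)$ such that $\sum_n\beta^n|\sigma_n|\lesssim\ep$.
\end{proposition}

The proof is in Section~\ref{S.kernel}.

\subsection*{Step 2: Existence on a uniform time interval}
The next result, proved in Section~\ref{S.res}, says that the locked states of the chain form an isolating block. Let $\cQ:=[-\frac12,\frac12]^{N-1}$.

\begin{proposition}\label{P.block}
For every large $k$ there is $\sigma_*>0$, independent of $N$, with the following property. There are a compact set $\cB\subset\cZ$, a smooth map $U=(U_1,\dots,U_{N-1})$ defined near $\cB$ with $U(\cB)\subset\cQ$, and a continuous map $z^0:\cQ\to\cB$ with $U\circ z^0=\mathrm{id}$. Let $z(t)$ be any solution of \eqref{PVpert} with $\sum\beta^n|\sigma_n|\le\sigma_*$ and $z(0)\in z^0(\cQ)$, and suppose that it stays in $\cB$ on $[0,t_0]\subset[0,1]$. Then:
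\begin{itemize}
\item[\rm(a)] if $z(t_0)\in\pd\cB$, then $U(z(t_0))\in\pd\cQ$;
\item[\rm(b)] if $|U_n(z(t_0))|=\frac12$, then $\frac{\mathrm d}{\mathrm dt}|U_n(z(t))|>0$ at $t=t_0$.
\end{itemize}
\end{proposition}

The third ingredient, proved in Section~\ref{S.core}, is that well-prepared patches stay nearly circular for as long as their centroids remain in $\cZ$.

\begin{proposition}\label{P.core}
Let $k$ be large, $\ep$ small and $N$ large. There is a continuous map assigning to each $z\in\cZ$ a normalized configuration $\Ga^\ap(z)$ with centroids $z$, such that every solution of \eqref{trunc} on $[0,t_0]\subset[0,1]$ that starts at some $\Ga^\ap(z)$ satisfies $[\Xi_n(t)]\le\frac1{20}$ for all $n$ and $t$.
\end{proposition}

We take $\ep$ so small that the sum in Proposition~\ref{P.trunc} is at most $\sigma_*$. For $w\in\cQ$, solve \eqref{trunc} with initial datum $\Ga^\ap(z^0(w))$. By Propositions~\ref{P.trunc} and~\ref{P.core}, the solution can be continued past any time $t<1$ up to which its centroids $z^w(t)$ have stayed in $\cB$.

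We claim that, for some $w$, they stay in $\cB$ on all of $[0,1]$. Otherwise, each $z^w$ lies on $\pd\cB$ at a first time $t(w)<1$. By Proposition~\ref{P.block}, $U(z^w(t(w)))\in\pd\cQ$, and $z^w$ is outside $\cB$ immediately after $t(w)$. Continuous dependence on the data then shows that $t(w)$ is continuous. If $w\in\pd\cQ$, then $t(w)=0$ by (b). Thus $w\mapsto U(z^w(t(w)))$ is a retraction of $\cQ$ onto its boundary, which is impossible.

Hence, for all large $N$, system \eqref{trunc} has a normalized solution on $[0,1]$ with $z(t)\in\cZ$ and $[\Xi_n(t)]\le\frac1{20}$.

\subsection*{Step 3: Convergence to a solution of the Euler equations}
Choose $e_N\in C^1$ with $|\dot e_N|\le\ep$ and $e_N\to e$ uniformly, and let $\Ga^N$ be the solution given by Step 2 for $e_N$. For fixed $n$, the maps $(\al,t)\mapsto\Ga_n^N(\al,t)$ are uniformly Lipschitz and take values in a compact subset of $\C\setminus\{0\}$. Along a subsequence they converge uniformly, for every $n$. By Fatou's lemma the limits satisfy $[\Xi_n]\le\frac1{20}$, so they bound $C^1$ Jordan domains $D_n(t)$. The indicator functions converge in $C([0,1],L^p)$.

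The levels beyond $n_0$ and the central disc contribute $O((\mu b^{p-1})^{n_0})$ to $\|\om^N\|_{L^p}^p$. By \eqref{Lp}, it follows that $\om^N\to\om$ in $C([0,1],L^p)$. The supports are uniformly bounded, so the Hardy--Littlewood--Sobolev inequality gives $K*\om^N\to u$ in $C([0,1],L^3\cap L^4)$. This proves (i). Since $E$ is continuous on $L^p$ functions supported in a fixed ball, Proposition~\ref{P.trunc} gives the first assertion of (iv).

For $N\ge2n$, the patches of level $n$ are transported by $K*\om^N$. In the limit we get
\[
\pd_t\mathbf 1_{D_n}+\Div(u\mathbf 1_{D_n})=0,
\]
and likewise for the rotated copies. Away from the origin $\om$ is locally bounded, so $u$ is locally log-Lipschitz there, and (iii) follows. Because $u\om\in C([0,1],L^1)$, we may sum these equations over all the patches and obtain \eqref{euler} on the whole plane.

Let $\Pi:=(-\Delta)^{-1}\Div\Div(u\otimes u)$. The identity $\operatorname{curl}\Div(u\otimes u)=\Div(u\om)$ holds by approximation in $L^{4/3}$. Therefore the field
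\[
u(t)-u(0)+\int_0^t\big(\Div(u\otimes u)+\nabla\Pi\big)\dd t'
\]
has zero curl and zero divergence. It belongs to $L^3+W^{-1,3/2}$, so it vanishes. This proves (ii).

Finally, let $\mathcal D$ be the left-hand side of the local balance in (iv). By the commutator argument of \cite{CET,DR}, $\mathcal D$ vanishes on any open set where $u$ is H\"older continuous in space with exponent larger than $1/3$, uniformly in time. So it is supported on $\{x=0\}$. Let $\chi\in C_c^\infty(\R^2)$ equal $1$ near $0$, and set $\chi_R:=\chi(\cdot/R)$. If a test function $\varphi$ vanishes on $\{x=0\}$, then $\nabla(\varphi\chi_R)$ stays bounded as $R\to0$. The energy flux is in $L^1$, so $\mathcal D(\varphi)=\mathcal D(\varphi\chi_R)\to0$. Thus $\mathcal D=d(t)\delta_{x=0}$ for some distribution $d$.

To find $d$, test with $\chi_R$ and let $R\to\infty$. The flux term tends to zero. Since $u=O(|x|^{-1})$ and $u(t)-u(0)=O(|x|^{-2})$ at infinity, an integration by parts gives
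\[
\frac12\int\big(|u(t)|^2-|u(0)|^2\big)\dd x=E[\om(t)]-E[\om(0)].
\]
Hence $d=\dot e$, and Theorem~\ref{T.main} is proved.\qed

\begin{remark}\label{R.L2}
To obtain $u\in C([0,1],L^2)$, add a level of patches $n=-1$ with $m_{-1}:=-1$ and $\nu_{-1}:=-\ep^{-2}b^{-1}$, so that the total circulation vanishes. Start it at $z_{-1}=2R$ and add the condition $R<|z_{-1}|<3R$ to $\cZ$. Here $R$ is large, and is chosen after $k$ and before $\ep$. The new centroids move with speed $O(1/R)$, so the condition persists. The new level adds $O(R^{-k})$ to $\sum_{n\ge0}\beta^n|\sigma_n|$, so Proposition~\ref{P.block} still applies to the levels $n\ge0$. Sections~\ref{S.kernel} and~\ref{S.core} apply with $|m_{-1}|$, $|\nu_{-1}|$ and $\Om_{-1}:=|z_{-1}|^{-2}$ in the estimates, because they do not use the sign of this level.
\end{remark}

\section{Resonance estimates}\label{S.res}

Here we prove Proposition~\ref{P.block}. In this section the constants depend only on $\delta$, and $o(1)$ refers to the limit $k\to\infty$, uniformly in $n$ and $N$. A prime denotes the derivative with respect to the time $kt$. Until Subsection~\ref{SS.block} we consider the unperturbed system \eqref{PV}.

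\subsection{Partial energies as coordinates}
Set
\[
y_n:=k\log(\Om_n/a^n),\qquad\phi_n:=k\arg(z_{n+1}/z_n),\qquad\eta:=(\mu/a)^{k/2}.
\]
Then
\[
\Om_n=a^ne^{y_n/k},\qquad X_{nj}=\eta^{j-n}e^{-(y_j-y_n)/2+i(\phi_n+\dots+\phi_{j-1})},
\]
and \eqref{PV} gives
\begin{equation}\label{yphi}
y_n'=i\Om_n(g_n-\bar g_n),\qquad\phi_n'=\Om_{n+1}\Re g_{n+1}-\Om_n\Re g_n .
\end{equation}
We regard $\eta$ and $1/k$ as independent small parameters in \eqref{yphi}. For all their values,
\begin{equation}\label{X'}
X_{nj}'=iX_{nj}(\Om_j\bar g_j-\Om_n\bar g_n).
\end{equation}
Define
\[
Y_n:=y_n-2\kappa\sum_{j>n}\mu^{j-n}\log|1-X_{nj}|,\qquad H_n:=\sum_{j=n}^N\beta^jY_j .
\]
Up to constants, $H_n$ is the energy of the levels $j\ge n$ together with the central vortex. It changes only through the work done by the outer levels:
\begin{equation}\label{flux}
H_n'=2\kappa\sum_{l<n\le j}\mu^{l+j}\,\Om_j\Im\big(\bar g_jf(X_{lj})\big).
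\end{equation}
To check this, let $g_j^n$ be $g_j$ with the terms of index $l<n$ removed. By \eqref{X'}, the derivative of $-\kappa\sum_{n\le l<j}\mu^{l+j}\log(1-X_{lj})$ is $-i\sum_{j\ge n}\beta^j\Om_j\bar g_j(g_j^n-1)$. Adding its conjugate and $\sum_{j\ge n}\beta^jy_j'$ gives $2\sum_{j\ge n}\beta^j\Om_j\Im(\bar g_jg_j^n)$. Here we may replace $g_j^n$ by $g_j^n-g_j$, which yields \eqref{flux}.

We use the coordinates
\[
h_n:=H_n/W_n,\quad\text{where }W_n:=\sum_{j=n}^N\beta^j,
\]
and we set $P_n:=h_{n+1}-h_n$ for $n<N$ and $\Lambda_n:=a^ne^{h_n/k}$. With the convention that the last term is absent for $n=N$,
\begin{equation}\label{Yh}
Y_n=h_n-\beta^{-n}W_{n+1}P_n,\qquad0\le\beta^{-n}W_{n+1}\le\frac\beta{1-\beta}.
\end{equation}

Call a family $A_n(P,\phi,\eta,1/k)$ \emph{admissible} if it has the following two properties, uniformly in $n$ and $N$.
\begin{itemize}
\item It is holomorphic and bounded on a fixed complex neighborhood, in the supremum norm, of $\{P=0,\ \phi\text{ real},\ \eta=1/k=0\}$.
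\item Its coefficient of $\eta^q$ depends only on the variables with indices within a distance $C_q$ of $n$, and contains only harmonics $e^{i\mathbf r\cdot\phi}$ with $|\mathbf r|_1\le q$.
\end{itemize}
Conjugates are extended holomorphically, so $\bar X_{nj}$ is $X_{nj}$ with $\phi$ replaced by $-\phi$. Since $Y_n-y_n=O(\eta)$, the contraction principle in $\ell^\infty$ solves \eqref{Yh} for $y$. Expanding in $\eta$ shows that $y_n-h_n$ is admissible. By \eqref{yphi} and \eqref{flux},
\begin{equation}\label{hphi}
h_n'=\Lambda_n\mathsf F_n,\qquad\phi_n'=\Lambda_n\mathsf G_n,
\end{equation}
with admissible $\mathsf F_n$ and $\mathsf G_n$. The function $\mathsf F_n$ is odd in $\phi$ and vanishes at $\eta=0$. The function $\mathsf G_n$ is even in $\phi$. Its value $\mathsf G_n^0(P)$ at $\eta=0$ is $(\Om_{n+1}-\Om_n)/\Lambda_n$, evaluated at $y=Y$.

\subsection{Averaging}

\begin{lemma}\label{L.avg}
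There is a change of variables $\tilde h_n=h_n+O(\eta)$, $\tilde\phi_n=\phi_n+O(\eta)$, with admissible corrections, such that
\begin{align}
\tilde h_n'&=\tilde\Lambda_n\Big[\eta^{a+1}\sum_{j=1}^{N-1}c_{nj}(\tilde P,1/k)\sin(\tilde\phi_j-a\tilde\phi_{j-1})+O(\eta^{a+2})\Big],\label{avg1}\\
\tilde\phi_n'&=\tilde\Lambda_n\big[\mathsf G_n^0(\tilde P)+\eta\,\mathsf G_n^1(\tilde P,\eta,1/k)+O(\eta^{a+1})\big].\label{avg2}
\end{align}
Here $\tilde P$ and $\tilde\Lambda$ are defined in terms of $\tilde h$. The functions $c_{nj}$ and $\mathsf G^1_n$ are holomorphic and bounded, and $c_{nj}=0$ for $|n-j|>C$.
\end{lemma}

\begin{proof}
Call a harmonic $\mathbf r$ resonant if $\sum r_ja^j=0$. The first nonzero entry of a resonant $\mathbf r$ is a multiple of $a$. So if $0<|\mathbf r|_1\le a+1$, then $\mathbf r\cdot\phi=\pm(\phi_j-a\phi_{j-1})$ for some $j$.

For $q=1,\dots,a+1$ in turn, we replace $(h_n,\phi_n)$ by $(h_n+\eta^q\mathsf A_n,\phi_n+\eta^q\mathsf B_n)$. Let $\mathsf D_n:=\sum_j(\Lambda_j/\Lambda_n)\mathsf G_j^0\pd_{\phi_j}$. The coefficients of order less than $q$ in \eqref{hphi} do not change, and those of order $q$ change by
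\[
\mathsf D_n\mathsf A_n\qquad\text{and}\qquad\mathsf D_n\mathsf B_n-\Lambda_n^{-1}\sum_j\mathsf A_j\,\pd_{h_j}(\Lambda_n\mathsf G_n^0).
\]
The operator $\mathsf D_n$ multiplies $e^{i\mathbf r\cdot\phi}$ by $i(a-1)\sum r_ja^{j-n}+O(1/k)$. Up to translation of the indices, only finitely many harmonics occur, so this factor is bounded away from zero on the nonresonant ones. We can therefore choose $\mathsf A$, and then $\mathsf B$, to remove all nonresonant terms of order $q$.

The function $\mathsf A_n$ is even in $\phi$ and $\mathsf B_n$ is odd. Both have degree at most $q$ and involve only indices near $n$. So the change of variables is invertible on a slightly smaller neighborhood, and it preserves the form \eqref{hphi}, admissibility and parity. After the last step only resonant harmonics remain up to order $a+1$, and by parity the first equation contains only sines. The remainders are bounded by Cauchy's estimate in $\eta$.
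\end{proof}

\subsection{The resonant coefficient}

\begin{lemma}\label{L.coef}
There is a constant $c_*\ne0$ such that, for $1\le j\le N-1$,
\[
c_{nj}(0,0)=c_*\frac{\beta^n}{W_n}\big(\mathbf 1_{j=n-1}-\beta\,\mathbf 1_{j=n}\big).
\]
\end{lemma}

\begin{proof}
Set $1/k=0$, so that $\Om_n=a^n$ and $\kappa=2(1-\mu)/(1+\mu)$. Express all quantities in the variables of Lemma~\ref{L.avg} and evaluate them at $\tilde P=0$. They become series in the monomials $\eta^qe^{i\mathbf r\cdot\tilde\phi}$ with $|\mathbf r|_1\le q$.

Fix $j$. The monomials with $q>r_{j-1}-r_j$ or $q>a+1$ span an ideal, and we compute modulo this ideal. What remains are polynomials in
\[
\tilde X:=\eta e^{i\tilde\phi_{j-1}},\qquad\tilde Z:=\eta e^{-i\tilde\phi_j}.
\]
All the $X_{nl}$ and $\bar X_{nl}$ vanish, except for $X:=X_{j-1,j}=\tilde X(1+\cdots)$ and $Z:=\bar X_{j,j+1}=\tilde Z(1+\cdots)$. Let $\langle\cdot\rangle$ denote the coefficient of $\tilde X^a\tilde Z$. By \eqref{avg1}, $\langle\tilde h_n'\rangle=\frac i2a^nc_{nj}(0,0)$.

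Put $\varpi:=a^j-a^{j-1}$. By Lemma~\ref{L.avg}, on series that vanish at $\eta=0$ the time derivative acts as $i\varpi(\tilde X\pd_{\tilde X}-a\tilde Z\pd_{\tilde Z})$. The derivative of such a series thus has no term $\tilde X^a\tilde Z$. Applying this to $\tilde h_n-h_n$ and to $Y_l-y_l$, we find
\begin{equation}\label{drift}
\langle\tilde h_n'\rangle=W_n^{-1}\sum_{l\ge n}\beta^l\langle y_l'\rangle .
\end{equation}
By \eqref{yphi}, $y_l'=0$ unless $l\in\{j-1,j,j+1\}$. We have $\sum\beta^l\langle y_l'\rangle=0$ because $H_0'=0$. We also have $\sum\beta^la^{-l}y_l'=0$, because $\sum\beta^l(g_l-1)=0$. Hence the three numbers $\beta^l\langle y_l'\rangle$ are proportional to $(1,-(a+1),a)$. It remains to compute
\[
\langle y_{j+1}'\rangle=ia^{j+1}\kappa\mu^{-1}\langle Z\rangle .
\]

Equation \eqref{X'} and its conjugate give
\[
X'=iX\big(\varpi+a^j\kappa\mu f(Z)\big),\qquad Z'=-i\varpi Z\big(a+\varsigma f(X)\big),\qquad\varsigma:=\frac{a\kappa}{(a-1)\mu}.
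\]
The first equation implies $X=\tilde X$ modulo $\tilde Z$. Write $Z=\tilde Z\,w(\tilde X)$ modulo $\tilde Z^2$. The second equation becomes $\tilde X\pd_{\tilde X}w=-\varsigma f(\tilde X)w$ with $w(0)=1$, so $w=(1-\tilde X)^\varsigma$ up to degree $a$. Therefore $\langle Z\rangle=(-1)^a\binom\varsigma a$, and \eqref{drift} gives the stated formula with
\[
c_*=2\kappa\mu^{-1}(-1)^a\binom\varsigma a .
\]
The number $\varsigma$ is a nonconstant rational function of the transcendental number $\mu$, with rational coefficients. It is therefore not an integer, and $c_*\neq0$.
\end{proof}

\subsection{Proof of Proposition \ref{P.block}}\label{SS.block}
We return to $\eta=(\mu/a)^{k/2}$, so that $k\eta\to0$, and take $\sigma_*:=\eta^{a+2}$. We work in the region where $|\tilde h_0|\le1$ and $\|\tilde P\|_\infty$ is smaller than a fixed small constant. For large $k$ this region lies in $\cZ$, and there $\tilde\Lambda_n\gtrsim\beta^{-n}$.

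The terms $\sigma_l$ in \eqref{PVpert} change $Y_j'$ by $O(\sum_{l\ge j}(C\eta)^{l-j}|\sigma_l|)$. So they change $h_n'$ and $\phi_n'$ by
\[
O\Big(\sum_{l\ge n}\beta^{l-n}|\sigma_l|\Big)=O(\beta^{-n}\sigma_*)=O(\tilde\Lambda_n\eta^{a+2}).
\]
The variables $\tilde h_n,\tilde\phi_n$ depend only on boundedly many neighboring $h_j,\phi_j$. Hence \eqref{avg1} and \eqref{avg2} remain valid for the perturbed system.

For $1\le n\le N-1$, define the angle $\vartheta_n$ as $\tilde\phi_n-a\tilde\phi_{n-1}$ if $c_*>0$, and as $\tilde\phi_n-a\tilde\phi_{n-1}-\pi$ if $c_*<0$. By \eqref{avg2},
\[
\vartheta_n'=\tilde\Lambda_{n+1}\big[k^{-1}\Phi_n(\tilde P)+O(\eta^{a+1})\big],
\]
where $\Phi_n$ does not depend on the angles and $\Phi_n(0)=O(k\eta)$. Note that
\[
\Om_{n+1}-(a+1)\Om_n+a\Om_{n-1}=a^{n+1}(e^{y_{n+1}/k}-e^{y_n/k})-a^n(e^{y_n/k}-e^{y_{n-1}/k}).
\]
So, up to $o(1)$ in the $C^1$ norm, $\Phi_n$ is the linear function $(Y_{n+1}-Y_n)-a^{-1}(Y_n-Y_{n-1})$ of $P$. By \eqref{Yh}, and since $\beta<2/a=1/50$, the function $\Phi_n(P)-P_n$ has Lipschitz constant at most $\frac18$ on $\ell^\infty$. The contraction principle gives a point $P^*=O(k\eta)$ with $P_0^*=0$ and $\Phi_n(P^*)=0$ for $1\le n\le N-1$.

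Now set
\[
\lambda:=\Big(\frac{|c_*|\eta^{a+1}}k\Big)^{1/2},\qquad I_n:=\frac{\tilde P_n-P_n^*}{k\lambda},\qquad U_n:=I_n+\vartheta_n,\qquad S_n:=I_n-\vartheta_n,
\]
where $\vartheta_n$ is taken in $(-\pi,\pi]$. We define
\[
\cB:=\big\{|\tilde h_0|\le1,\ \ |I_0|\le\tfrac12,\ \ |U_n|\le\tfrac12\text{ and }|S_n|\le\tfrac12\text{ for }1\le n\le N-1\big\}.
\]
On $\cB$ we have $|I_n|,|\vartheta_n|\le\frac12$ and $\tilde P=o(1)$. In particular $c_{nj}=c_{nj}(0,0)+o(1)$. Use Lemma~\ref{L.coef} together with the bounds $1-\beta\le\beta^n/W_n\le1$ and $|\sin\vartheta_n-\vartheta_n|\le\frac1{48}$. For $1\le n\le N-1$ we obtain
\[
\Big|\frac{I_n'}{\lambda\tilde\Lambda_{n+1}}-\vartheta_n\Big|\le\frac1{48}+\beta+\frac1a+o(1),\qquad
\Big|\frac{\vartheta_n'}{\lambda\tilde\Lambda_{n+1}}-I_n\Big|\le\frac1{16}+o(1).
\]
Consequently, for large $k$,
\begin{equation}\label{saddle}
\Big|\frac{U_n'}{\lambda\tilde\Lambda_{n+1}}-U_n\Big|\le\frac14,\qquad\Big|\frac{S_n'}{\lambda\tilde\Lambda_{n+1}}+S_n\Big|\le\frac14 .
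\end{equation}
Moreover, $|\tilde h_0'|+|I_0'|\lesssim\lambda$. So these two variables change by $O(k\lambda)=o(1)$ while $t\le1$.

Let $z^0(w)$ be the point with $U=w$, $S=0$ and $\tilde h_0=I_0=\tilde\phi_0=\arg z_0=0$, computed with real-valued angles. This is a continuous function of $w$. A solution that starts at $z^0(w)$ and remains in $\cB$ has $\tilde h_0,I_0=o(1)$, and $|S_n|\le\frac14$ by \eqref{saddle}. This proves (a). The first inequality in \eqref{saddle} proves (b).\qed

\section{Kernel estimates}\label{S.kernel}

\subsection{The velocity of a configuration}
Near $D_n$ we split $u$ into the field induced by $D_n$ and the rest, which we call $u_n^\ext$. On $\Ga_n$, the first part equals $\nu_n\rho_n\cK[\Xi_n]$, where
\[
\cK[\Xi](\al):=-\frac1{2\pi}\int_0^{2\pi}\log|\Xi(\al)-\Xi(\al')|\,\pd_\al\Xi(\al')\dd\al'
\]
is the contour dynamics operator \cite[Chapter 8]{MB}.

\begin{lemma}\label{L.K}
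For $s=1,2$, the map $\xi\mapsto\cK[e^{i\al}+\xi]$ is real analytic from the unit ball of $A^s$ to $A^s$, with bounded derivatives on smaller balls. Its Taylor coefficients at $0$ send trigonometric polynomials to trigonometric polynomials. Moreover $\cK[e^{i\al}]=\frac i2e^{i\al}$, and the operator $\mathcal A:=\frac12\pd_\al-\mathrm d\cK[e^{i\al}]$ is given by
\begin{equation}\label{A}
(\mathcal A\xi)_r=\tfrac i2(r-1)\xi_r\quad(r\ge1),\qquad(\mathcal A\xi)_r=\tfrac i2\big(r\xi_r+\overline{\xi_{2-r}}\big)\quad(r\le0).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Delta\xi:=(\xi(\al)-\xi(\al'))/(e^{i\al}-e^{i\al'})$. The logarithm in $\cK$ equals
\[
\log|e^{i\al}-e^{i\al'}|+\Re\log(1+\Delta\xi).
\]
The first term contributes the multiplier $\frac i2\sgn r$ applied to $e^{i\al}+\xi$. We expand the second in powers of $\Delta\xi$.

The function $\Delta e^{ir\al}$ is a sum of $|r|$ terms $\pm e^{i(r'\al+r''\al')}$ with $|r'|\le|r|$ and with distinct values of $r''$. Consider
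\[
\int\Delta e^{ir_1\al}\cdots\Delta e^{ir_q\al}\,ir_0e^{ir_0\al'}\dd\al',\qquad R:=\max_{1\le l\le q}|r_l| .
\]
The integration fixes the term taken from the factor with $|r_l|=R$. So the result is a sum of at most $|r_1\cdots r_q|/R$ exponentials, each with coefficient of size $2\pi|r_0|$ and frequency at most $qR$. Its $A^s$ norm is therefore at most $Cq^s\prod_{l=0}^q(1+|r_l|)^s$. The same holds for the conjugate terms, which proves the first two assertions.

The terms of degree one show that $\mathrm d\cK[e^{i\al}]$ sends $\xi_re^{ir\al}$ to
\[
\tfrac i2\mathbf 1_{r\ge1}\,\xi_re^{ir\al}-\tfrac i2\mathbf 1_{r\ge2}\,\bar\xi_re^{i(2-r)\al},
\]
and this gives \eqref{A}.
\end{proof}

For $|x-z_n|<|z_n|/k$, the external field is given by
\begin{equation}\label{ext}
\begin{aligned}
ix\,\overline{u_n^\ext(x)}={}&\mu^{N+1}+\sum_{j>n}\frac{m_j|D_j|}{\pi\rho_j^2}
+\frac{m_n}{k\pi\rho_n^2}\sum_{l=1}^{k-1}\int_{D_n}\frac{x\dd x'}{x-e^{2\pi il/k}x'}\\
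&+\sum_{j>n}\frac{m_j}{\pi\rho_j^2}\int_{D_j}f\big((x'/x)^k\big)\dd x'-\sum_{j<n}\frac{m_j}{\pi\rho_j^2}\int_{D_j}f\big((x/x')^k\big)\dd x'.
\end{aligned}
\end{equation}
By Green's formula, the $j$-th term in the second line is an analytic function of $\log(x/z_j)$, $\arg z_j$, $\ep_j$ and $\Xi_j\in A^1$. For large $k$, this function and each of its derivatives are $O(m_n2^{-k|n-j|})$. The last term in the first line satisfies the same bounds with $j=n$. For normalized configurations the first two terms add up to the constant $\mu^{n+1}$.

In particular, $u_n^\ext$ is of size $\Om_n|z_n|$, which by \eqref{epn} is a constant multiple of $\ep_n\nu_n\rho_n$. We also note that, on $\cZ$,
\begin{equation}\label{ratios}
\frac{m_j}{m_n},\ \ \frac{\nu_j}{\nu_n},\ \ \frac{\Om_j}{\Om_n},\ \ \frac{\ep_j}{\ep_n}\ \le\ a^{2|n-j|}.
\end{equation}

\subsection{Proof of Proposition \ref{P.trunc}}
The regularity of the right-hand side follows from Lemma~\ref{L.K} and \eqref{ext}. The latter also gives $\Im(\bar z_Nu(z_N))\gtrsim m_N$, so that $|\sigma|\lesssim\ep\beta^{-N}$. Areas are preserved because $u$ is divergence free.

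Write $u=\nabla^\perp\psi$. If the vorticity is moved by a field $w$, then $\frac{\mathrm d}{\mathrm dt}E=-\int\om^Nw\cdot\nabla\psi\dd x$. On the outer patches $w=u$, and the integrand vanishes. On a disc, $u(z_n)$ is the mean of $u$, so it is orthogonal to the mean of $\nabla\psi$. The central disc does not move. Only the radial push contributes, and
\[
\frac{\mathrm dE}{\mathrm dt}=-2\pi m_N\sigma\,z_N\cdot\nabla\psi(z_N)=-2\pi m_N\sigma\Im(\bar z_Nu(z_N))=\dot e .
\]

Since $K$ is odd, the field induced by $D_n$ has mean zero over $D_n$. So, apart from the push, $\dot z_n$ is the mean of $u_n^\ext$ over $D_n$. Replacing $x$ and $x'$ by the centroids in \eqref{ext} produces \eqref{PV}. By \eqref{ratios}, the error is $O(\ep_n\Om_n|z_n|)$. Thus \eqref{epn} gives
\[
\sum_n\beta^n|\sigma_n|\lesssim\beta^N|\sigma|+\sum_n\beta^n\Om_n\ep_n\lesssim\ep+\ep\sum_na^{3\delta n-\frac72\delta n}\lesssim\ep,
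\]
which completes the proof.\qed

\subsection{The linearized equations}\label{SS.lin}
Let $\Ga$ be a smooth configuration. Let $v=(v_n)$ be a variation of it, with $v_n$ constant for $n>N/2$. We define its normal component, and the corresponding variation of the stream function, by
\[
\zeta_n[v]:=\rho_n^{-2}\,v_n\times\pd_\al\Ga_n,\qquad
\psi_\zeta(x):=\sum_j\frac{\nu_j\rho_j^2}{2\pi}\int\log|x^k-\Ga_j(\al')^k|\,\zeta_j(\al')\dd\al' .
\]
For $n\le N/2$ we have $F_n\times\pd_\al\Ga_n=-\pd_\al(\psi\circ\Ga_n)$. The variation of $\psi\circ\Ga_n$ is $\psi_\zeta\circ\Ga_n-F_n\times v_n$. Differentiating along $v$, we find
\begin{equation}\label{var}
(\mathrm dF_n(\Ga)v)\times\pd_\al\Ga_n+v_n\times\pd_\al F_n(\Ga)=-\pd_\al(\psi_\zeta\circ\Ga_n).
\end{equation}
Given real numbers $c_n$, we accordingly define
\begin{equation}\label{L}
(\cL\zeta)_n:=-\pd_\al\big(\nu_nc_n\zeta_n+\rho_n^{-2}\psi_\zeta\circ\Ga_n\big),\qquad n\le N/2 .
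\end{equation}

For $n>N/2$ the function $\zeta_n$ has only the modes $\pm1$. In this case we set $c_n:=0$ and $(\cL\zeta)_n:=\zeta_n[\mathrm dF(\Ga)v]$. This is a sum of two terms. The first is the projection of \eqref{L} onto the modes $\pm1$, with the contribution of $D_n$ itself left out of $\psi_\zeta$. The second is induced by the map $v_n\mapsto\nabla u_n^\ext(z_n)v_n$.

On complex sequences $\zeta$ with mean zero and Fourier coefficients $\zeta_{nr}$, consider the indefinite Hermitian form
\begin{equation}\label{form}
\sum_n\nu_n\rho_n^4\sum_{r\ne0}\frac{|\zeta_{nr}|^2}r .
\end{equation}
It does not depend on $\Ga$, and $\cL$ is skew with respect to it. For the terms of the type \eqref{L}, this is because the kernel $\nu_n\rho_n^2\nu_j\rho_j^2\log|\Ga_n(\al)^k-\Ga_j(\al')^k|$ is symmetric. For the remaining term, it is because $\nabla u_n^\ext$ has zero trace, and so is skew for the area form of the plane.

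\section{Core estimates}\label{S.core}

This section proves Proposition~\ref{P.core}. We first construct, as formal power series in $\ep$, patch shapes that are functions of the positions $z$. Then we construct amplitudes for the boundary waves whose moduli are formally conserved. Truncating both at a high order gives the stability estimate.

\subsection{Local series}
Write $\mathsf d_j$ for either of the derivatives $\pd/\pd\log|z_j|$ and $\pd/\pd\arg z_j$. A family of smooth functions $A_J$ on $\cZ$, indexed by tuples $J$ of levels, is \emph{$\gamma$-local} if
\[
|\mathsf d_{j_1}\cdots\mathsf d_{j_s}A_J|\le C_s\,\gamma^{\diam(J\cup\{j_1,\dots,j_s\})}\qquad\text{for all }s\ge0,
\]
with $C_s$ independent of $N$ and of the indices. The following rules are immediate for $\gamma\le\frac14$.
\begin{itemize}
\item Sums of $\gamma$-local families are $\gamma$-local, and so are products of such families that share an index.
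\item Multiplication by one of the ratios \eqref{ratios}, with $n,j\in J$, replaces $\gamma$ by $a^2\gamma$.
\item Summation over one of several indices replaces $\gamma$ by $2\gamma$.
\end{itemize}

We consider formal series $\sum_q\ep_n^qA_J^{(q)}$, where $n$ is the first index in $J$. The coefficients are scalars, trigonometric polynomials, or matrices that involve finitely many Fourier modes. Such a series is \emph{local} if, for each $q$, the modes involved are bounded uniformly in $J$ and $N$, and $A^{(q)}_J$ is $L_q2^{-k}$-local for all $k\ge k_q$, with $L_q$ independent of $k$. Any finite number of the operations above preserves local series.

Given a vector field $\dot z=V(z)$, we write $\pd_V$ for the derivative along it. If $V_j/(\Om_jz_j)$ is a local series, then $\Om_n^{-1}\pd_V$ preserves local series.

\subsection{The shape of the cores}

\begin{lemma}\label{L.shape}
There are local series $V_n/(\Om_nz_n)$, for $n\le N$, and local series $\Xi_n=e^{i\al}+O(\ep_n)$ and $c_n=\frac12+O(\ep_n)$, for $n\le N/2$, with the following properties. The series $c_n$ is real, the formal configuration $\Ga_n=z_n+\rho_n\Xi_n$ is normalized with centroids $z$, the series $V_n$ is the mean of $u_n^\ext$ over $D_n$, and
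\begin{equation}\label{inv}
(\pd_V+\nu_nc_n\pd_\al)\Ga_n=F_n(\Ga),\qquad0\le n\le N.
\end{equation}
\end{lemma}

\begin{proof}
We define $V_n$ as the mean of $u_n^\ext$ over $D_n$. Then \eqref{inv} holds for the discs. For $n\le N/2$ we introduce unknowns $\ell_n\in\R$ and $\hat\ell_n\in\C$, and solve
\begin{equation}\label{shape}
\nu_n^{-1}\pd_V\Xi_n+c_n\pd_\al\Xi_n-\cK[\Xi_n]-\frac{u_n^\ext\circ\Ga_n-V_n}{\nu_n\rho_n}=\ell_n\Xi_n+\hat\ell_n .
\end{equation}
We require the region enclosed by $\Xi_n$ to have area $\pi$ and centroid $0$, and the coefficient of $e^{i\al}$ in $\Xi_n$ to be real.

The first and fourth terms of \eqref{shape} carry a factor $\ep_n$. So the equation holds at order zero with $\ell_n=\hat\ell_n=0$. At order $q\ge1$, the new coefficients $\xi,c,\ell,\hat\ell$ must satisfy
\[
\mathcal A\xi+(ic-\ell)e^{i\al}-\hat\ell=R_n,
\]
where $R_n$ is determined by the coefficients of lower order at all levels. By Lemma~\ref{L.K}, formula \eqref{ext} and the rules above, $R_n$ is a trigonometric polynomial with the required locality. By \eqref{A}, the modes $r\ge2$ and then the modes $r\le-1$ determine the corresponding $\xi_r$. The constraints prescribe $\xi_1$ and $\xi_0+\bar\xi_2$ in terms of lower orders. The modes $r=1,0$ then determine $c$, $\ell$ and $\hat\ell$.

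It remains to see that $\ell_n=\hat\ell_n=0$. Regard each term of \eqref{shape} as a velocity for the curve $\Xi_n$. No term on the left changes the enclosed area or its first moment. For the first term this follows from the constraints. The second term is tangential. The third and the fourth are boundary values of divergence-free fields with mean zero over the region. The right-hand side changes the area at the rate $2\pi\ell_n$ and the first moment at the rate $\pi\hat\ell_n$. So both vanish, and \eqref{inv} follows.
\end{proof}

\subsection{The amplitudes of the boundary waves}
Let $\cL$ and $\zeta[\cdot]$ be as in Subsection~\ref{SS.lin}, for the formal $\Ga$ and $c_n$ of Lemma~\ref{L.shape}. We call a mode $(n,r)$ \emph{fast} if $|r|\ge2$, and \emph{slow} if $|r|=1$. Fast modes occur only for $n\le N/2$.

\begin{lemma}\label{L.waves}
There is an operator $B(z)$ on sequences with mean zero such that $B-\mathrm{Id}$ is a local series without constant term and, for every fast mode, the row $B_{nr}$ satisfies
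\begin{equation}\label{B}
\pd_VB_{nr}+B_{nr}\cL=i\,\tau_{nr}B_{nr},\qquad B_{nr}\,\zeta[\mathsf d_j\Ga]=0\quad\text{for all }\mathsf d_j .
\end{equation}
Here $\tau_{nr}$ is real, and $\nu_n^{-1}\tau_{nr}+c_nr-\frac12\sgn r$ are the entries of a diagonal local series without constant term.
\end{lemma}

\begin{proof}
We split $\log|\Xi_n(\al)-\Xi_n(\al')|$ as in the proof of Lemma~\ref{L.K}. Its singular part and the transport term in \eqref{L} give the diagonal operator $-i\nu_n(c_nr-\frac12\sgn r)$. In the other kernels we may drop the terms that are independent of $\al$ or of $\al'$. For $j\ne n$, this leaves $\log|1-(\Ga_j/\Ga_n)^{\pm k}|$, with the sign of $j-n$. So the rest of $\nu_n^{-1}\cL$, including the rows of the discs, is a local series without constant term. The leading part of $\cL$ is therefore the diagonal operator
\[
\cL_0:=-\tfrac i2\nu_n(r-\sgn r).
\]

Consider two distinct modes $(n,r)$ and $(j,r')$, at least one of them fast, with $|r|,|r'|\le M$. Since no nonzero power of $b$ is rational, the corresponding eigenvalues of $\cL_0$ differ by at least $C_M^{-1}\min(\nu_n,\nu_j)$.

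We make successive substitutions $\zeta\mapsto e^{-T}\zeta$, where $T$ has order $q=1,2,\dots$ in $\ep$. Each one replaces $\cL$ by $e^{-T}\cL e^T-e^{-T}\pd_Ve^T$. Since $\nu_n^{-1}\pd_V$ has order two, the terms of order less than $q$ in $\nu_n^{-1}\cL$ do not change, and the term of order $q$ changes by $\nu_n^{-1}[\cL_0,T]$. Dividing by the differences of eigenvalues, we choose $T$ to cancel all off-diagonal entries of order $q$, except those between two slow modes. This $T$ is local. It is also skew for \eqref{form}, because the entries being canceled are skew and $\cL_0$ is diagonal and imaginary. As \eqref{form} does not depend on $z$, the new operator is again skew.

Let $B$ be the product of all the factors $e^{-T}$. In the final operator, each fast row contains only its diagonal entry, which is imaginary by skewness. This is the first identity in \eqref{B}.

For the second one, apply $\mathsf d_j$ to \eqref{inv}:
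\[
(\pd_V+\nu_nc_n\pd_\al)\mathsf d_j\Ga_n=\mathrm dF_n(\Ga)\mathsf d_j\Ga-[\mathsf d_j,\pd_V]\Ga_n-\nu_n(\mathsf d_jc_n)\pd_\al\Ga_n .
\]
The last term is tangential. So \eqref{var} and \eqref{inv} give
\[
\pd_V\zeta[\mathsf d_j\Ga]=\cL\zeta[\mathsf d_j\Ga]-\zeta\big[[\mathsf d_j,\pd_V]\Ga\big].
\]
The sequence $\zeta[\mathsf d_j\Ga]$ has mean zero because the areas do not depend on $z$. The commutator $[\mathsf d_j,\pd_V]$ is a combination of the $\mathsf d_l$ whose coefficients are power series in $\ep$. Hence the vector $w$ of all the quantities $B_{nr}\zeta[\mathsf d_j\Ga]$ satisfies
\[
i\tau_{nr}w=\pd_Vw+\mathsf Mw
\]
for a matrix $\mathsf M$ of power series. Now $w$ is a Laurent series in $\ep$, and $\tau_{nr}$ begins with a nonzero multiple of $\ep^{-2}$. Comparing the terms of lowest order shows that $w=0$.
\end{proof}

\subsection{Proof of Proposition \ref{P.core}}
Let $q_*:=\lceil8/\delta\rceil$, so that $\ep_n^{q_*}\lesssim\nu_n^{-20}$ by \eqref{epn}. We truncate all the local series after order $q_*$, and keep the names $V,c_n,B,\tau_{nr}$. We then translate and dilate each $\Xi_n$ by $O(\ep_n^{q_*+1})$ to make its area and centroid exact. This defines $\Ga^\ap_n=z_n+\rho_n\Xi_n^\ap$. From now on $\cL$ and $\zeta[\cdot]$ refer to $\Ga^\ap$. We write $B_n\zeta:=\sum_{|r|\ge2}(B_{nr}\zeta)e^{ir\al}$, ignoring the means of $\zeta$, and $\tau_n$ for the multiplier $\tau_{nr}$.

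Since $q_*$ does not depend on $k$, we can take $k$ so large that all the coefficients involved are $\gamma$-local with $\gamma:=a^{-100}$. By Taylor's formula in $\ep$, whose remainders are estimated by the same rules, \eqref{inv} and \eqref{B} become
\begin{align}
\|(\pd_V+\nu_nc_n\pd_\al)\Ga_n^\ap-F_n(\Ga^\ap)\|_{A^2}&\lesssim\rho_n\nu_n^{-19},\label{r1}\\
\|(\pd_VB_n+B_n\cL-i\tau_nB_n)\zeta\|&\lesssim\nu_n^{-19}\sum_j\gamma^{|n-j|}\|\zeta_j\|,\label{r2}\\
\|B_n\zeta[\mathsf d_j\Ga^\ap]\|&\lesssim\nu_n^{-20}\gamma^{|n-j|}.\label{r3}
\end{align}
In \eqref{r2}, $\zeta$ has mean zero. No derivative is lost there: $B-\mathrm{Id}$ involves finitely many modes, $\cL$ and $\tau_n$ contain the same transport term, and the nonsingular kernels in $\cL$ are smooth. We will repeatedly use that $\sum_j\gamma^{|n-j|}\nu_j^{s}\lesssim\nu_n^s$ for $|s|\le21$.

Consider a solution of \eqref{trunc} that starts at a configuration $\Ga^\ap(z(0))$, and let $z(t)$ be its centroids. Shifting the parameter of each curve by $\int_0^t\nu_nc_n(z)\dd t'$ turns $\pd_t$ into $\cT:=\pd_t+\nu_nc_n\pd_\al$ in \eqref{trunc}. It does not affect $[\Xi_n]$. Put
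\[
v:=\Ga-\Ga^\ap(z(t)),\qquad\zeta:=\zeta[v],\qquad\hat V:=\dot z-V(z).
\]
Then $v(0)=0$, and $v_n=0$ for $n>N/2$. By continuity, it is enough to show that the bound
\begin{equation}\label{boot}
\|v_n\|\le\rho_n\nu_n^{-10}\qquad\text{for all }n,
\end{equation}
assumed on an interval $[0,t_1]\subset[0,1]$, implies $\|v_n\|\lesssim\rho_n\nu_n^{-18}$ on that interval. Indeed, $\nu_n\ge\ep^{-2}$ is large, and $\|\Xi_n^\ap-e^{i\al}\|\lesssim\ep$.

\medskip
\noindent\emph{The equation for $\zeta$.} The two configurations $\Ga$ and $\Ga^\ap(z)$ have the same areas and centroids. Expanding these identities to first order in $v$ gives
\begin{equation}\label{low}
|\zeta_{n0}|\lesssim\nu_n^{-20},\qquad|\zeta_{n,\pm1}|\lesssim\ep\|\zeta_n\|+\nu_n^{-20}.
\end{equation}
The mean of $u_n^\ext$ over $D_n$ does not depend on how the curves are parametrized, so its differential depends only on $\zeta$. By \eqref{ext},
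\begin{equation}\label{hatV}
\frac{|\hat V_n|}{\Om_n|z_n|}\lesssim\sum_j\gamma^{|n-j|}\|\zeta_j\|+\nu_n^{-20}\lesssim\nu_n^{-10},
\end{equation}
except that $\hat V_N$ also contains the push $\sigma z_N$.

The push can be ignored in what follows. Indeed, $|\sigma|+|\sigma z_N|/\rho_N\lesssim\nu_N$, and the push enters the estimates at a level $n\le N/2$ only through local coefficients with indices $n$ and $N$. Its contribution is thus $O(\gamma^{N/2}\nu_N)$. This is smaller than $\nu_n^{-19}$ once $N$ is large in terms of $\ep$.

We have $\cT\Ga_n^\ap=(\pd_V+\nu_nc_n\pd_\al)\Ga_n^\ap+\pd_{\hat V}\Ga_n^\ap$. We expand $F(\Ga)$ about $\Ga^\ap$, and bound the quadratic remainder by Lemma~\ref{L.K}, \eqref{ext} and \eqref{boot}. With \eqref{r1}, this gives
\begin{equation}\label{veq}
\cT v_n=\mathrm dF_n(\Ga^\ap)v-\pd_{\hat V}\Ga_n^\ap+O(\rho_n\nu_n^{-19})\qquad\text{in }A^1 .
\end{equation}
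By \eqref{r1} and \eqref{hatV}, we also have
\begin{equation}\label{tang}
\cT\pd_\al\Ga_n^\ap=\pd_\al F_n(\Ga^\ap)+O(\rho_n\nu_n^{-9})\qquad\text{in }A^1 .
\end{equation}
Combining these two equations with \eqref{var}, we obtain at all levels
\begin{equation}\label{zeq}
\pd_t\zeta_n=(\cL\zeta)_n-\zeta_n[\pd_{\hat V}\Ga^\ap]+O(\nu_n^{-19}).
\end{equation}
The means of $\zeta$ may be removed from $\cL\zeta$. By \eqref{ext} and \eqref{low}, their contribution is at most a constant times
\[
\nu_n\sum_j\big(\gamma^{|n-j|}+\mu^{j-n}\mathbf 1_{j>n}\big)\nu_j^{-20}\lesssim\nu_n^{-19}.
\]

\medskip
\noindent\emph{The normal component.} Let $n\le N/2$. By \eqref{zeq},
\[
(\pd_t-i\tau_n)B_n\zeta=(\pd_VB_n+B_n\cL-i\tau_nB_n)\zeta+(\pd_{\hat V}B_n)\zeta-B_n\zeta[\pd_{\hat V}\Ga^\ap]+O(\nu_n^{-19}).
\]
The first term on the right is controlled by \eqref{r2}, the second by \eqref{boot} and \eqref{hatV}, and the third by \eqref{r3}. All three are $O(\nu_n^{-19})$ in $A^1$. Since $\tau_{nr}$ is real, we can integrate mode by mode and get $\|B_n\zeta\|\lesssim\nu_n^{-19}$. Together with \eqref{low}, this gives
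\[
\|\zeta_n\|\lesssim\nu_n^{-19}+\ep\sum_j\gamma^{|n-j|}\|\zeta_j\| .
\]
Recall that $\zeta_j=0$ for $j>N/2$. We multiply by $\nu_n^{19}$, take the maximum over $n$ and absorb the last term. The result is
\begin{equation}\label{zbound}
\|\zeta_n\|\lesssim\nu_n^{-19}.
\end{equation}

\medskip
\noindent\emph{The tangential component.} Write
\[
v_n=\chi_n\pd_\al\Ga_n^\ap+v_n^\perp,\qquad v_n^\perp:=-i\rho_n^2\zeta_n\frac{\pd_\al\Ga_n^\ap}{|\pd_\al\Ga_n^\ap|^2},
\]
with $\chi_n$ real. A tangential variation only reparametrizes the curves. Therefore
\[
\mathrm dF_n(\Ga^\ap)v=\chi_n\pd_\al F_n(\Ga^\ap)+\mathrm dF_n(\Ga^\ap)v^\perp .
\]
Inserting this in \eqref{veq} and using \eqref{tang}, we get
\[
(\cT\chi_n)\,\pd_\al\Ga_n^\ap=\mathrm dF_n(\Ga^\ap)v^\perp-\cT v_n^\perp-\pd_{\hat V}\Ga_n^\ap+O(\rho_n\nu_n^{-19}).
\]
Now take the tangential component. This removes the part of $\cT v_n^\perp$ that contains $\cT\zeta_n$. By \eqref{zbound} and the first inequality in \eqref{hatV}, all the remaining terms on the right are $O(\rho_n\nu_n^{-18})$ in $A^1$. Translations in $\al$ are isometries of $A^1$, so $\|\chi_n\|\lesssim\nu_n^{-18}$.

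We conclude that $\|v_n\|\lesssim\rho_n\nu_n^{-18}$. This improves \eqref{boot} and proves Proposition~\ref{P.core}.\qed

\end{document}
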